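\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\N}{\mathbb N}
\newcommand{\w}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\lm}{\lambda}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bD}{\mathbf D}
\newcommand{\bI}{\mathbf I}
\newcommand{\bS}{\mathbf S}
\newcommand{\bU}{\mathbf U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\LO}{\mathrm{LO}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wf}{\operatorname{wf}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\red}[1]{\langle #1\rangle}

\begin{document}

\title[Inverse limits of tent map cores]
{The homeomorphism problem for inverse limits of tent map cores is not Borel}
\author{Claude}
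\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_s$ be the inverse limit of the tent map of slope $s$ restricted to its core. The Core Ingram Conjecture asserts that $s$ is a complete topological invariant of $X_s$. We show that these continua admit no Borel classification at all: the set of pairs $(s,t)$ with $X_s$ homeomorphic to $X_t$ is complete analytic. This holds in every interval of slopes in $(\sqrt2,2)$, and already for maps whose postcritical $\w$-limit set is a Cantor set. To each countable ordinal $\alpha$ we attach a continuum $Y_\alpha$. We recover $\alpha$ from the limit complexity of the points at which $Y_\alpha$ folds in two directions, and we realize $Y_\alpha$ by a Cantor set of slopes in every such interval.
\end{abstract}

\maketitle

\section{Introduction}

Let $T_s(x)=\min\{sx,s(1-x)\}$ be the tent map with slope $s\in(\sqrt2,2)$ and critical point $c$, and let $X_s$ be the inverse limit of $T_s$ on its core $[T_s^2(c),T_s(c)]$. The inverse limit on the whole unit interval consists of $X_s$ and a ray accumulating on it. Ingram's Conjecture, that these larger spaces are pairwise non-homeomorphic, was proved by Barge, Bruin and \v Stimac, \cite{BBS}. Their proof reads the slope off the ray. The corresponding statement for the indecomposable continua $X_s$ is the Core Ingram Conjecture. It is known when the orbit of $c$ is finite, \cite{Kai}, \cite{Sti}, for Fibonacci-like maps, \cite{BS}, and when $c$ is non-recurrent, \cite{ABC}.

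Another line of work looks for invariants in the local structure of $X_s$. The points having no neighborhood homeomorphic to a Cantor set of open arcs are exactly those whose coordinates all lie in $\w(c)$, \cite{Rai}. Good, Knight and Raines, \cite{GKR}, used well-founded trees to show that this set can have arbitrarily large countable Cantor--Bendixson height, even when the height of $\w(c)$ is small.

We ask here whether any definable invariant, the slope or another, classifies the spaces $X_s$. We show that
$$\{(s,t):X_s\text{ is homeomorphic to }X_t\}$$
is a complete analytic subset of the plane, and in particular is not Borel. So there is no Borel assignment of complete invariants whose comparison is a Borel relation. This excludes, for example, real numbers, sequences of symbols up to tail equivalence, and countable sets of real numbers. In all our examples $\w(c)$ is a Cantor set. Thus the Core Ingram Conjecture fails even among spaces that are locally a Cantor set of arcs outside a nowhere dense set.

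The proof matches cores with countable ordinals. Roughly speaking, a point in the interior of an arc is a \emph{double fold} if nearby arcs turn back at that point from both directions. We build continua $Y_\alpha$ in which the scattered sets of double folds have heights cofinal in $\alpha$. Then, from a linear order $L$ on $\N$, we compute a slope whose core is $Y_\alpha$, where $\alpha$ is the order type of the largest well-ordered initial segment of $L$. The slope depends continuously on $L$, but the space forgets the ill-founded part of $L$.

Several ideas come from earlier work. The spaces $Y_\alpha$ are generic inverse limits in the style of Irwin and Solecki, \cite{IS}, and of the approximate theory of Barto\v s and Kubi\'s, \cite{BK}. Steering the critical orbit to create prescribed folds goes back to Barge, Brucks and Diamond, \cite{BBD}, and Brucks and Bruin, \cite{BB}, who used it to prescribe subcontinua. Here the whole space has to be prescribed, so the main task is to prevent unwanted folds. Non-Borel classification problems are known for other classes of continua, \cite{CDM}, for ergodic transformations, \cite{FRW}, and for Cantor minimal systems, \cite{DGKKK}.

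Section \ref{prelims} collects facts about inverse limits, folding maps and tent maps. In Section \ref{marked} we define the continua $Y_\alpha$. The main theorem is stated in Section \ref{main}. Its proof occupies Section \ref{constructions}, where the slopes are constructed, and Section \ref{restrictions}, where $\alpha$ is recovered from $Y_\alpha$. In Section \ref{final} we deduce that the homeomorphism relation is complete analytic.

\section{Preliminaries}\label{prelims}

Throughout, $I=[0,1]$, and $[x,y]$ is the closed interval with endpoints $x$ and $y$ in either order. Juxtaposition denotes composition, $\|\cdot\|$ is the supremum norm, and \emph{monotone} is meant in the weak sense.

For continuous maps $p_k:I\to I$, $k\ge0$, put $p_{k,l}=p_k\cdots p_{l-1}$ and
$$\varprojlim p_k=\{(y_0,y_1,\dots):p_k(y_{k+1})=y_k\},\qquad \pi_k(y)=y_k.$$
We use the following standard facts; see \cite{Nad} for background. The diameters of the fibers of $\pi_k$ tend uniformly to $0$. The union of two intersecting arcs in $\varprojlim p_k$ is an arc. An inverse limit of nondegenerate intervals under monotone surjections is an arc, and the projections are monotone on it. The next lemma is a form of Brown's approximation theorem, \cite{Bro}.

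\begin{lemma}\label{brown}
Suppose that $\|hp_k-hp'_k\|\le2^{-k}$ for every $k$ and every composition $h=h_i\cdots h_{k-1}$ with $i\le k$ and $h_l\in\{p_l,p_l'\}$. Then $\varprojlim p_k$ and $\varprojlim p'_k$ are homeomorphic.
\end{lemma}

\begin{proof}
The limits $\Phi(y)_i=\lim_kp'_{i,k}(y_k)$ and $\Psi(y)_i=\lim_kp_{i,k}(y_k)$ are uniform and define continuous maps between the two spaces. For $y\in\varprojlim p_k$ we have $|p_{i,k}p'_{k,l}(y_l)-y_i|\le2^{1-k}$, so $\Psi\Phi=\id$. Likewise $\Phi\Psi=\id$.
\end{proof}

A \emph{path} is a continuous real function on a compact interval whose domain can be cut into finitely many intervals, on each of which it is constant or injective. A value taken on a nondegenerate interval of constancy is a \emph{flat value}, and a path without flat values is \emph{light}. A \emph{lap} is a maximal interval of monotonicity. A \emph{turning point} is a point that lies in two laps. A \emph{fold} is a path with at most two laps, and a path is \emph{foldable} if it is a composition of folds. Restrictions of foldable paths are foldable.

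\begin{lemma}\label{fold}
\begin{enumerate}
\item If $h$ is foldable, then every closed interval $K$ in its domain contains an interval that $h$ maps monotonically onto $h(K)$.
\item A nonconstant foldable path has the form $\phi_0\phi_1\cdots\phi_k\mu$, where $\mu$ is monotone and onto $I$, $\phi_0$ is injective, and $\phi_1,\dots,\phi_k$ are light two-lap folds of $I$ onto $I$. Whether a path is foldable depends only on its sequence of initial, turning and final values.
\item Let $a\le b<b'\le a'$. Suppose that a path $h$ on $[a,a']$ is foldable on $[a,b']$ and on $[b,a']$, that it is monotone on $[b,b']$, and that $h[b,b']$ contains $h[a,b]$ or $h[b',a']$. Then $h$ is foldable.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (1) holds for folds and passes to compositions.

For (2), make all factors surjective by restricting them. Every path is a light path composed with a monotone surjection. Factor the outermost fold in this way, absorb the monotone factor into the next fold, and continue. The last assertion follows because light paths with the same sequence of values differ by a homeomorphism of their domains.

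For (3), we may assume that $h$ is light and $h[a,b]\subseteq h[b,b']$. Call a turning point $d$ a \emph{crease} if $h\psi=h$ for some decreasing homeomorphism $\psi$ of $[a,d]$ onto an interval with left endpoint $d$. If $d\le b$ is a crease, then $h$ is the composition of $h|_{[d,a']}$ with a fold, and we finish by induction on the number of laps. So it suffices to find a crease for any light foldable path $h$ on $[a,b']$ that has several laps, the last of which covers its image.

Write $h=h_1\phi$, where $\phi$ is a light fold with turning point $d$. If $\phi[a,d]\subseteq\phi[d,b']$, then $d$ is a crease. Otherwise a proper terminal part of $h|_{[a,d]}$ is a mirror copy of $h|_{[d,b']}$. Let $b''\le d$ be the right endpoint of the copy of the last lap. Then $h|_{[a,b'']}$ satisfies the same hypotheses and has fewer laps, so it has a crease by induction.
\end{proof}

For $\sqrt2<s<2$ the map $T_s$ is locally eventually onto on its core and has entropy $\log s$. In particular, its kneading sequence determines $s$; see \cite{BBbook}. We choose coordinates in which the right branch does not depend on $s$. Rescale the core affinely to $I$, so that the inverse of the right branch is $\tau_s(x)=1-x/s$. Put $\tau(x)=1-x/2$. The increasing affine map of $[0,1-1/s]$ onto $[0,1/2]$ extends uniquely to a homeomorphism of $I$ conjugating $\tau_s$ to $\tau$, and this homeomorphism depends continuously on $s$.

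From now on $T_s:I\to I$ denotes the conjugated map. Thus $c=1/2$, $T_s=\tau^{-1}$ on $[c,1]$, and the fixed point is $r=2/3$. Also $T_s$ increases on $[0,c]$ and $0<T_s(0)<r$. Let $q_s\in(0,c)$ be the other preimage of $r$. Call $s$ \emph{terminating} if $T_s^\nu(c)=r$ for some $\nu$.

\begin{lemma}\label{param}
Terminating slopes are dense in $(\sqrt2,2)$. If $\nu$ is least with $T_s^\nu(c)=r$, then $T_t^\nu(c)-r$ changes sign at $t=s$.
\end{lemma}

\begin{proof}
Suppose an interval of slopes contains no terminating one. For $t$ in it, no preimage of $r$ has $0$, $c$ or $1$ in its orbit. So the points of each $T_t^{-n}(r)$ move continuously with $t$ and never collide, appear or disappear. The preimages of $r$ are dense, so these maps are all conjugate. This is impossible, since their entropies differ.

For $t$ near $s$, each of the equations $T_t^\nu(c)=r$ and $T_t^\nu(c)=\tau^a(q_t)$ determines the kneading sequence, and so has at most one solution. If there were no change of sign, then for large $a$ of the appropriate parity the second equation would have solutions on both sides of $s$.
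\end{proof}

\section{Marked Intervals and Limit Types}\label{marked}

Let $Z^{(\beta)}$ be the iterated Cantor--Bendixson derivatives of a space $Z$. A point has \emph{limit type} $\beta$ if it lies in $Z^{(\beta)}\setminus Z^{(\beta+1)}$. The \emph{height} of $Z$ is the least $\beta$ with $Z^{(\beta)}=\emptyset$, and is $\infty$ if there is none. For a linear order $L$, let $\wf(L)$ be the order type of its largest well-ordered initial segment.

Fix a countable linear order $L$, possibly empty, and adjoin a largest element $\infty$. A \emph{marked interval} is a nondegenerate compact interval with a closed set of \emph{vertices}, including its endpoints, in which each vertex $v$ has a \emph{label} $\lm(v)\in L\cup\{\infty\}$ and a \emph{reach} $R(v)$. The reach is a closed interval, possibly degenerate, that contains $v$ and whose endpoints are vertices. The reach of an endpoint is the whole interval. A pair $(v,y)$ with $y\in R(v)$ is an \emph{arm}.

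Informally, an arm permits a path to come from $y$, turn at $v$ and go back, and labels bound the limit types of double folds. Unless we say otherwise, the interval is $I$ and the vertex set is finite. We write $\bI$ for $I$ with vertices $0$ and $1$, both labeled $\infty$.

Let $g$ be a path on a marked interval $\bB$, monotone on an interval $K$. A vertex $v$ is \emph{exposed on $K$} if $v\in K\subseteq R(v)$ and $g(v)$ is not an endpoint of $g(K)$. A foldable path $g:\bB\to\bA$ is \emph{admissible} if its flat values are vertices and the following hold.
\begin{enumerate}
\item[(A1)] If $g$ is monotone on $[x,y]$, and either $(x,y)$ is an arm or $x$ is a turning point of $g$, then $(gx,gy)$ is an arm.
\item[(A2)] If $v$ is exposed on $K$, then $\lm(v)\le\lm(gv)$. If $\lm(u)\ne\infty$, then at most one vertex exposed on $K$ has image $u$ and label $\lm(u)$.
\end{enumerate}
In particular, vertices and turning points are sent to vertices.

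\begin{lemma}\label{compose}
If $f$ and $g$ are admissible, then so is $gf$.
\end{lemma}

\begin{proof}
A flat value of $gf$ is a flat value of $g$ or the image of a flat value of $f$, so it is a vertex.

For (A1) it is enough to treat an interval $[x,y]$ on which $gf$ is monotone and nonconstant. If $x$ is a turning point, move it to the end of the lap containing $[x,y]$; this does not change $gf(x)$. Choose $[a,b]\subseteq[x,y]$, with $a$ nearer to $x$, that $f$ maps monotonically onto $f[x,y]$. Then $g$ is monotone on $[fa,fb]$, $gf(a)=gf(x)$ and $gf(b)=gf(y)$. If $f$ is nonconstant on $[x,a]$, then $a$ is a turning point of $f$, so $(fa,fb)$ is an arm. Otherwise take $a=x$. Again $(fa,fb)$ is an arm, unless $x$ is a turning point of $gf$ but not of $f$. In that case $fa$ is a turning point of $g$. In every case (A1) for $g$ finishes the argument.

For (A2), let $gf$ be monotone on $K$, and let $f$ map $K'\subseteq K$ monotonically onto $f(K)$. If $v$ is exposed on $K$ for $gf$, then $v$ is exposed on $K'$ for $f$, and by (A1) $fv$ is exposed on $f(K)$ for $g$. Both parts of (A2) follow.
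\end{proof}

The \emph{trace} of an admissible $g:\bB\to\bA$ lists, in order, the components of the preimage of the vertex set of $\bA$. For each component it records the value of $g$ and the vertices of $\bB$ lying there. Between consecutive components $g$ is injective. Write $g\sim g'$ if the traces agree. The trace of a composition is determined by the traces of its factors. Moreover,
\begin{equation}\label{repar}
g\sim g'\ \Longrightarrow\ \inf_\theta\|g\theta-g'\|=0,
\end{equation}
where $\theta$ ranges over the homeomorphisms of $\bB$ fixing every vertex. To see this, match the two paths exactly outside the preimages of small neighborhoods of the vertices.

An \emph{embedding} is an admissible increasing injection $j$ with the following property: if $R(v)$ contains the right endpoint and $v$ is not that endpoint, then $R(jv)$ contains the right endpoint. For an increasing injection, being an embedding depends only on its values at vertices. A \emph{morphism} is an admissible $g:\bB\to\bA$ that has a \emph{section}, by which we mean an embedding $j:\bA\to\bB$ with $gj\sim\id$. Equivalently, $gj$ is monotone and fixes every vertex. Morphisms are closed under composition, and an admissible map with the trace of a morphism is a morphism. Collapsing everything but one gap between vertices gives a morphism from any marked interval to $\bI$.

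Let $g:\bB\to\bA$ be a morphism with section $j$. Its \emph{tour} is the piecewise linear path $\zeta:[0,4]\to I$ with values
$$j(0),\ 1,\ 0,\ 1,\ j(0)\quad\text{at}\quad 0,\ 1,\ 2,\ 3,\ 4.$$
Let $\bB^*$ be $[0,4]$ with vertices $0$, $4$ and $2+v$, for $v$ a vertex of $\bB$. The endpoints have label $\infty$. The vertex $2+v$ has label $\lm(v)$ and reach $2+R(v)$, prolonged to $4$ if $v\ne1$ and $1\in R(v)$. Since $R(j(0))\supseteq[j(0),1]$, the map $\zeta:\bB^*\to\bB$ is admissible.

An admissible $h:\bD\to\bA$ \emph{contains the tour} of $g$ if there is an increasing homeomorphism $\theta$ of $[0,4]$ onto an interval $W\subseteq\bD$ such that:
\begin{enumerate}
\item[(T1)] the vertices of $\bD$ strictly between the endpoints of $W$ are the points $\theta(2+v)$, and $\theta$ preserves their labels and reaches, except that a reach ending at $4$ is prolonged to the right endpoint of $\bD$;
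\item[(T2)] $h\theta$ and $g\zeta$ have the same trace on $\bB^*$.
\end{enumerate}

\begin{lemma}\label{surgery}
If $h$ contains the tour of $g$, then there is a morphism $f:\bD\to\bB$ with $gf\sim h$. In particular, $h$ is a morphism.
\end{lemma}

\begin{proof}
Put $f=\zeta\theta^{-1}$ on $W$ and $f=jh$ elsewhere. By (T2), both $f|_W$ and $jh|_W$ begin with a monotone passage from $j(0)$ to $j(1)$ and end with the reverse passage. Outside $W$, $f$ takes values in $[j(0),j(1)]$. So $f$ is continuous, and it is foldable by Lemma \ref{fold}(2) and two applications of Lemma \ref{fold}(3). Its flat values are flat values of $jh$.

Let $W^\circ$ be $W$ without its endpoints, and let $x,y$ be as in (A1). If $x\in W^\circ$, then either $f(x)\in\{0,1\}$, or $[x,y]\subseteq\theta[2,3]$ and (T1) applies. If $x\notin W^\circ$ and $f(x)=j(0)$, then $f(y)\in[j(0),1]\subseteq R(j(0))$. If $x\notin W^\circ$ and $f(x)>j(0)$, then the laps through $x$ miss $W^\circ$, because $f$ rises on entering $W$ from either side. So we can use the admissibility of $jh$. This proves (A1).

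If an interval of monotonicity meets $W^\circ$, then its exposed vertices lie in $W^\circ$, and $f$ is injective on them and preserves their labels. On any other such interval $f=jh$. This proves (A2).

Finally, $v\mapsto\theta(2+v)$ is a section of $f$, and $gf\sim h$ follows from (T2) and $gj\sim\id$.
\end{proof}

\begin{lemma}\label{amalg}
For morphisms $g_i:\bB_i\to\bA$, $i=1,2$, there are a marked interval $\bD$ and morphisms $f_i:\bD\to\bB_i$ with $g_1f_1\sim g_2f_2$.
\end{lemma}

\begin{proof}
Let $h:[0,8]\to I$ be $g_1\zeta_1$ followed by $g_2\zeta_2$, and mark the two halves as (T1) prescribes. Each half begins with a monotone passage from $0$ to $1$ and ends with one from $1$ to $0$. By Lemma \ref{fold}(3) we can glue both halves to the path $1\to0\to1$ across the midpoint, so $h$ is foldable. Each half is admissible by Lemma \ref{compose}, and at the midpoint $h$ turns with value $0$, whose reach is $I$. Hence $h$ is admissible and contains both tours. Apply Lemma \ref{surgery} twice.
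\end{proof}

A sequence of morphisms $p_k:\bU_{k+1}\to\bU_k$ is \emph{$L$-generic} if for every $i$ and every morphism $g:\bB\to\bU_i$ there are $l>i$ and a morphism $f:\bU_l\to\bB$ with $gf\sim p_{i,l}$.

\begin{proposition}\label{generic}
There is an $L$-generic sequence starting at any given $\bU_0$. Up to homeomorphism, its inverse limit depends only on $\wf(L)$.
\end{proposition}

\begin{proof}
Up to isomorphism and $\sim$ there are only countably many morphisms into each $\bU_i$, so we can treat one at each stage. To treat $g:\bB\to\bU_i$ at stage $k\ge i$, use Lemma \ref{amalg} to get morphisms $g':\bD\to\bU_k$ and $f':\bD\to\bB$ with $p_{i,k}g'\sim gf'$. Any $p_k$ with $p_k\sim g'f$ for some morphism $f$ then meets the requirement. For instance, we can take $p_k=g'$.

Let $(p_k)$ and $(p_k')$ be $L$-generic. Amalgamating over $\bI$ and using genericity, we get a morphism $g_0:\bU'_{l_0}\to\bU_0$. Put $k_0=0$ and choose alternately morphisms $f_i$ and $g_{i+1}$ with
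$$g_if_i\sim p_{k_i,k_{i+1}},\qquad f_ig_{i+1}\sim p'_{l_i,l_{i+1}}.$$
By \eqref{repar} we can reparametrize each new map so that the two sides are as close as Lemma \ref{brown} requires. Then
$$\varprojlim p_k\cong\varprojlim g_if_i\cong\varprojlim f_ig_{i+1}\cong\varprojlim p_k'.$$

It remains to compare $L$ with its initial segment $\alpha=\wf(L)$. Replacing every label outside $\alpha$ by $\infty$ takes morphisms to morphisms. We claim that it takes an $L$-generic sequence to an $\alpha$-generic one. Let $g$ be a morphism, with labels in $\alpha\cup\{\infty\}$ and section $j$, from $\bB$ to the relabeled $\bU_i$. Consider the vertices $v$ of label $\infty$ that are exposed on some interval and for which the original label of $u=gv$ lies in $L\setminus\alpha$. Give such a $v$ the original label of $u$ if $v=j(u)$, and a smaller label in $L\setminus\alpha$ otherwise. This is possible because $L\setminus\alpha$ has no least element. Now $g$ is a morphism to the original $\bU_i$, with the same section. Apply $L$-genericity and relabel.
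\end{proof}

We write $Y_\alpha$ for the inverse limit of an $\alpha$-generic sequence.

\section{The Realization Theorem}\label{main}

Let $\LO$ be the compact space of linear orders on $\N$, viewed as a subspace of $\{0,1\}^{\N\times\N}$.

\begin{theorem}\label{mainthm}
The continua $Y_\alpha$, $\alpha<\w_1$, are pairwise non-homeomorphic. For every nondegenerate interval $\Omega_0\subseteq(\sqrt2,2)$ there is a continuous map
$$\LO\times\{0,1\}^\N\to\Omega_0,\qquad (L,\xi)\mapsto s(L,\xi),$$
one-to-one in $\xi$ for each $L$, such that for $s=s(L,\xi)$:
\begin{enumerate}
\item $X_s$ is homeomorphic to $Y_{\wf(L)}$;
\item the postcritical $\w$-limit set of $T_s$ is a Cantor set.
\end{enumerate}
\end{theorem}

The first assertion follows from Theorem \ref{rank}. The rest follows from Theorem \ref{slopes} and Proposition \ref{generic}.

\section{The Constructions}\label{constructions}

\begin{theorem}\label{slopes}
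For every nondegenerate interval $\Omega_0\subseteq(\sqrt2,2)$ there is a continuous map $s:\LO\times\{0,1\}^\N\to\Omega_0$, one-to-one in the second variable, such that $X_{s(L,\xi)}$ is homeomorphic to the inverse limit of an $L$-generic sequence and $\w(c)$ is a Cantor set for $T_{s(L,\xi)}$.
\end{theorem}

The slope will be a limit of terminating slopes, each carrying a finite marking that the dynamics preserves. We first describe these markings and the passage from one to the next.

The \emph{tiles} $I_a=\tau^a[0,c]$, $a\ge0$, have disjoint interiors and cover $I\setminus\{r\}$. The points lying in two tiles are the \emph{junctions} $\tau^a(c)$. Suppose that $x$ lies in exactly one tile $I_a$, and let $y'$ be the point of $I_a$ nearest to $y\in I$. Put
$$\bar x=\tau^{-a}x,\qquad \red{x,y}=(\tau^{-a}x,\tau^{-a}y').$$
For $x,y\in I_0$, with $T_tx$ neither $r$ nor a junction, define
$$G_t(x)=\overline{T_tx},\qquad \Gamma_t(x,y)=\red{T_tx,T_ty}.$$
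So $G_t$ is the first return map to $I_0$. Both maps are continuous in $(t,x,y)$ on their relatively open domain. We have $G_t(c)=0$, and every other value of $G_t$ lies in $(0,c)$. We call $x$ the \emph{tip} of the pair $(x,y)$.

A point $x$ \emph{lands} if the $G_t$-orbit of $\bar x$ reaches $q_t$, where the orbit stops. If moreover $\bar x\ne q_t$, then $T_t$ sends the last point before $q_t$ to some $\tau^a(q_t)$, and we call $a$ the \emph{signature} of $x$. Orbits that meet before reaching $q_t$ have the same signature. A landing point $x$ with $0<\bar x<c$ has a \emph{continuation} $x(t')$ for $t'$ near $t$, namely the nearby point with the same itinerary. It varies continuously and has the same signature.

A \emph{model} is a pair $(s,\bA)$, where $\bA$ is a finite marked interval on $I_0$, such that:
\begin{enumerate}
\item[(M1)] $0$, $c$ and $q_s$ are vertices with reach $I_0$ and label $\infty$;
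\item[(M2)] every vertex $v$ lands, say $G_s^{m(v)}(v)=q_s$;
\item[(M3)] if $v\ne q_s$, then $\Gamma_s$ takes arms at $v$ to arms, and $\lm(v)\le\lm(G_sv)$.
\end{enumerate}
Every terminating slope has a model: take the $G_s$-orbit of $c$, with all reaches $I_0$ and all labels $\infty$.

A model defines a marked interval $\bS$ on $I$ with infinitely many vertices. The points $0$, $1$, $r$ and the junctions have reach $I$ and label $\infty$. The other vertices are the points $x=\tau^av$, where $v\ne0,c$ is a vertex of $\bA$. Such an $x$ has label $\lm(v)$, and $(x,y)$ is an arm exactly when $\red{x,y}$ is an arm of $\bA$. Thus a reach that gets to the end of its tile is prolonged to the end of $I$.

\begin{claim}\label{Tadm}
$T_s:\bS\to\bS$ is admissible.
\end{claim}

\begin{proof}
The points $1$, $r$, $q_s$ and the junctions, including the turning point $c$, go to vertices with reach $I$ and label $\infty$. Let $x$ be any other vertex, and let $T_s$ be monotone on $[x,y]$. Then $\red{T_sx,T_sy}$ equals $\red{x,y}$ if $x>c$, and $\Gamma_s(x,y)$ if $x<c$. Now use (M3) and the fact that $T_s$ is light.
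\end{proof}

A \emph{frame} for a model consists of an integer $N\ge2$ and pairwise disjoint closed intervals $C_v$, called \emph{cells}, where $C_v$ is a neighborhood in $I_0$ of the vertex $v$. Interiors of subsets of $I_0$ are taken relative to $I_0$. The \emph{blocks} are the finitely many components of $\tau^NI\cup\bigcup_{a,v}\tau^aC_v$.

Let $\bU$ be the finite marked interval obtained from $\bS$ by keeping only $\tau^N(q_s)$ and the vertices outside $\tau^NI$, with their labels and reaches. Each block is a neighborhood of exactly one vertex of $\bU$. Let $\kappa:I\to I$ be a monotone surjection that collapses each block to its vertex and is injective elsewhere. For $N$ large and the cells small, $\kappa$ can be taken as close to the identity as we wish.

\begin{proposition}\label{step}
Let a model $(s,\bA)$, a frame, a morphism $g:\bB\to\bU$ and $\eps>0$ be given. Then there are a model $(t,\bA')$ with $0<|t-s|<\eps$ and an integer $n'\ge1$ such that:
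\begin{enumerate}
\item the vertices of $\bA'$ lie in the interiors of the cells, and their labels are $\infty$ or labels of $\bB$;
\item the $T_t$-orbit of $c$ returns to within $\eps$ of $c$;
\item for every frame of $(t,\bA')$, with marked interval $\bU'$, the map $\kappa T_t^{n'}:\bU'\to\bU$ is admissible and contains the tour of $g$.
\end{enumerate}
\end{proposition}

Fix the data of the proposition. Let $\tilde R(v)$ be the smallest interval containing all cells that meet $R(v)$, and put
$$\cO=\bigcup_v\,\Int C_v\times\Int\tilde R(v).$$
This open set contains the arms of $\bA$, and every pair lying in the interior of one cell. A pair $(x,y)$ is \emph{$t$-safe} if $x$ lands and the whole $\Gamma_t$-orbit of $\red{x,y}$ lies in $\cO$. Safety persists when $y$ is moved toward $x$. It also persists under small changes of $t$ and $y$, if $x$ is replaced by its continuation. A slope $t$ is \emph{safe} if $(0,c)$ is $t$-safe. Thus $s$ is safe.

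Choose $\eta>0$ and a neighborhood $\Omega$ of $s$ with the following properties. The $\eta$-neighborhood of each vertex of $\bU$ lies in its block, and distinct blocks are more than $2\eta$ apart. For some fixed $M\ge2$ and all $t\in\Omega$,
\begin{equation}\label{M}
I_0\cap T_t^{-1}(\tau^MI)\subseteq\Int C_{q_s}.
\end{equation}
Finally, let $t\in\Omega$, let $u$ be a vertex of $\bU$, and let $x$ lie strictly inside a tile $I_a$ with $|x-u|<\eta$. Then $u=\tau^av$ for a vertex $v$ of $\bA$, and for $0\le i\le m(v)$:
\begin{enumerate}
\item[(a)] if $y$ is within $\eta$ of $R(u)$, then $\Gamma_t^i\red{x,y}$ lies in $\cO$ and has its tip in $C_{G_s^iv}$;
\item[(b)] if $|y-u|<\eta$, then both coordinates of $\Gamma^i_t\red{x,y}$ lie in $C_{G_s^iv}$.
\end{enumerate}
All this is possible by continuity, compactness and (M3).

Such an $x$ is a \emph{test point at $u$} if $G_s^{m(v)+1}(\bar x)=q_s$. The preimages of $q_s$ under $G_s$ accumulate at $q_s$ from both sides. Hence test points accumulate at $u$ from each side available in $I$, and their signatures tend to infinity as they approach $u$.

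Let $W\subseteq(0,1)$ be a closed interval and $n\ge M$. We say that $(W,n)$ is \emph{hidden} for $t$ if:
\begin{enumerate}
\item[(H1)] for each $i<n$, the set $T_t^iW\cap I_0$ lies in the interior of one cell;
\item[(H2)] $T_t^{n-M}W$ lies in the interior of $\tau^MI$.
\end{enumerate}
These conditions survive small changes of $t$ and $W$.

Suppose that $(W,n)$ is hidden for $t\in\Omega$, that $\gamma:\bD\to\bU$ is admissible, and that $\theta:\bD\to W$ is a homeomorphism with $\|T_t^n\theta-\gamma\|<\eta$. Call a vertex $z$ of $\bD$ \emph{good} if $\theta z$ is not a turning point of $T_t^n$ and $T_t^n\theta z$ is the continuation either of $\gamma z$ or of a test point at $\gamma z$.

\begin{claim}\label{safe}
In this situation let $(z,y)$ be an arm with $z$ good, and let $[z,y^*]$ be the longest initial part of $[z,y]$ on which $T_t^n\theta$ is monotone. Then:
\begin{enumerate}
\item on an initial part of $[z,y]$, the path $\gamma$ moves monotonically from $\gamma z$ to $\gamma y^*$;
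\item the $\Gamma_t$-orbit of $\red{\theta z,\theta y}$ consists of a \emph{hidden part}, followed by the orbit of $\red{T_t^n\theta z,T_t^n\theta y^*}$. The tips in the hidden part are those $T_t^i\theta z$, $i<n$, that lie in $I_0$, and each of its pairs lies in the interior of one cell;
\item $(\theta z,\theta y)$ is $t$-safe.
\end{enumerate}
\end{claim}

\begin{proof}
If $\gamma$ is not monotone on $[z,y^*]$, it first moves from the vertex $u=\gamma z$ to another vertex $u'$ and turns there. Being within $\eta$ of a monotone path, it cannot then move back by $2\eta$. So it reaches no other vertex, does not turn again, and ends between $u$ and $u'$. This gives (1).

For (2), put $x_i=T_t^i\theta z$ and $y_0=\theta y$. Let $y_i'=c$ if $c$ lies between $x_i$ and $y_i$, let $y_i'=y_i$ otherwise, and put $y_{i+1}=T_ty_i'$. Then $y_n=T_t^n\theta y^*$. Since $z$ is good, each $x_i$, $i\le n$, lies strictly inside a tile. If $x_i>c$, then $\red{x_{i+1},y_{i+1}}=\red{x_i,y_i}$. If $x_i<c$, then $\red{x_i,y_i}=(x_i,y_i')$ lies in $T_t^iW\cap I_0$, and $\Gamma_t$ takes it to $\red{x_{i+1},y_{i+1}}$. So (2) follows from (H1).

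By (1) and (A1), $\gamma y^*\in R(u)$. Hence $T_t^n\theta y^*$ is within $\eta$ of $R(u)$. Now (3) follows from (2) and (a), since every pair in $I_0$ with tip $q_t$ lies in $\cO$.
\end{proof}

The next claim creates a prescribed path one fold at a time, keeping the slope safe.

\begin{claim}\label{steer}
Let $\gamma=\phi_0\phi_1\cdots\phi_k:\bI\to\bU$ be admissible, where $\phi_0$ is a homeomorphism of $I$ and the other factors are light two-lap folds of $I$ onto $I$. Let $b$ be the turning point of $\phi_k$, or $\phi_0^{-1}(c)$ if $k=0$. For every $\delta>0$ there are a safe slope $t\in\Omega$ within $\delta$ of $s$, a hidden pair $(W,n)$ and a homeomorphism $\theta:I\to W$ such that $\|T_t^n\theta-\gamma\|<\delta$ and $\theta(b)$ is a junction.

If $k\ge1$, we can also require that $\theta(b)=c$, that $W$ has length less than $\delta$, and that the signature of $0$ exceeds $1/\delta$. If $k\ge2$, we can require in addition that the orbit of $c$ returns to within $\delta$ of $c$.
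\end{claim}

\begin{proof}
We may assume $\delta<\eta$. For $k=0$ take $t=s$, $n=M$ and $\theta=\tau^M\psi\phi_0$, where $\psi$ is a slight contraction about $c$.

Let $k\ge1$, write $\gamma=\gamma_1\phi_k$, and let $b_1$ be the distinguished point for $\gamma_1$. One lap of $\phi_k$ covers $I$. So $\gamma_1$ is a reparametrization of the part of $\gamma$ between an endpoint and the turning point $b$, and therefore $\gamma_1:\bI\to\bU$ is admissible.

Put $z=\phi_k(b)\in\{0,1\}$. Choose $z'$ very near $z$ such that $\gamma_1z'$ is a test point at $\gamma_1z$ with signature greater than $1/\delta$. Apply the induction hypothesis to $\gamma_1$ with a much smaller tolerance, obtaining $t_1,W_1,n_1,\theta_1$. Then $T_{t_1}^{n_1}\theta_1$ crosses the continuation of this test point near $z'$. Delete the short end of $W_1$ beyond such a crossing and reparametrize, keeping $\theta_1(b_1)$ fixed. Now $z$ is good and $\|T_{t_1}^{n_1}\theta_1-\gamma_1\|<\delta/2$. Put $x=\theta_1z$. By Claim \ref{safe}, $(x,\theta_1b_1)$ is $t_1$-safe.

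For $t$ near $t_1$, adjust $\theta_1$ and $W_1$ slightly so that $\theta_1z=x(t)$, again keeping $\theta_1(b_1)$ fixed. Then $(W_1,n_1)$ is still hidden, $(x(t),\theta_1b_1)$ is $t$-safe, and $\|T_t^{n_1}\theta_1-\gamma_1\|<\delta$.

Let $\nu$ be least with $T_{t_1}^\nu(c)=r$. Since $t_1$ is safe, there is a closed interval $Q$ about $c$, of length less than $\delta$, such that the following hold for all $t$ near $t_1$. The pair $(Q,\nu)$ satisfies (H1), and $c$ is the only turning point of $T_t^\nu$ in $Q$. The images of the two halves of $Q$ lie on one fixed side of $T_t^\nu(c)$, and their lengths are bounded below.

By Lemma \ref{param} and the intermediate value theorem, for every large $a$ there is a slope $t$, tending to $t_1$ as $a\to\infty$, with
$$T_t^\nu(c)=\tau^a(x(t)).$$
Choose the parity of $a$ so that $\tau^aW_1$ lies on the same side of this point as $T_t^\nu Q$. For large $a$, the images of both halves of $Q$ cover $\tau^aW_1$. Using one half for each lap of $\phi_k$, we obtain an injection $\theta:I\to Q$ with
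$$\theta(b)=c,\qquad T_t^\nu\theta=\tau^a\theta_1\phi_k.$$
Put $W=\theta(I)$ and $n=\nu+a+n_1$. Then $\|T_t^n\theta-\gamma\|<\delta$. The intervals $\tau^iW_1$, $i\ge1$, miss $I_0$, so $(W,n)$ is hidden.

We check that $t$ is safe. The $\Gamma_t$-orbit of $(0,c)$ stays close to its $\Gamma_{t_1}$-orbit, and so stays in $\cO$, up to the pair with tip $T_t^{\nu-1}(c)$. The next pair is $\red{\tau^ax(t),y}$ for some $y$ on the side of $T_t^\nu Q$. The junction $\theta_1b_1$ lies at or beyond the corresponding end of the tile of $x(t)$. So this pair is obtained from $\red{x(t),\theta_1b_1}$ by moving the second coordinate toward the tip, and it is safe.

The signature of $0$ is that of the chosen test point. If $k\ge2$, then $W_1$ lies within $\delta$ of $c$, and the orbit of $c$ passes through $x(t)\in W_1$.
\end{proof}

We can now build the new model. Let $\gamma^*=g\zeta:\bB^*\to\bU$, and write $\gamma^*=\gamma\mu$ with $\gamma$ light and $\mu:[0,4]\to I$ nondecreasing and onto. Then $\gamma:\bI\to\bU$ is admissible and onto. After $b=\mu(3)$ it retraces part of its course before $b$. So $\gamma$ has a factorization as in Claim \ref{steer} whose innermost fold turns at $b$. Here $k\ge2$, since $\gamma$ turns at $\mu(1)$, $\mu(2)$ and $\mu(3)$.

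Let $z$ range over the vertices of $\bB^*$ other than $0$ and $4$. Call $z$ \emph{dominant} if it is exposed for $\gamma^*$ on some interval and $\lm(z)=\lm(\gamma^*z)\ne\infty$. In that case $\gamma$ crosses $\gamma^*z$ at $\mu(z)$, so $\mu(z)<b$. A fiber of $\mu$ contains at most one dominant vertex, by (A2) applied to the intersection of two exposing intervals.

We can therefore choose points $\hat z<b$, strictly increasing with $z$ and as near to $\mu(z)$ as we wish, as follows. If $z$ is dominant, then $\hat z=\mu(z)$. Otherwise $\gamma$ crosses a test point at $\gamma^*z$ at the point $\hat z$. We take these test points with pairwise distinct signatures, larger than the signatures of all vertices of $\bA$. If the $\hat z$ are near enough to the $\mu(z)$, there is an increasing homeomorphism $\mu':[0,4]\to I$ with $\mu'(z)=\hat z$ and $\|\gamma\mu'-\gamma^*\|<\eta/2$.

Apply Claim \ref{steer} to $\gamma$ with $\delta<\eps$ very small. Compose the resulting homeomorphism with $\mu'$, and perturb it slightly to follow the finitely many chosen crossings. We obtain a safe slope $t$, a hidden pair $(W,n)$ with $r\notin W$, and a homeomorphism $\theta:[0,4]\to W$ such that
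\begin{equation}\label{close}
\|T_t^n\theta-\gamma^*\|<\eta,\qquad 3<\theta^{-1}(c)<4,\qquad\text{every $z$ is good.}
\end{equation}
The signature of $0$ for $t$ exceeds all the signatures mentioned above. In particular, $t\ne s$.

Next we move $W$ into an unmarked part of $I_0$. For large $a$ put
$$\theta'=(T_t|_{I_0})^{-1}\tau^a\theta,\qquad W'=\theta'[0,4],\qquad n'=1+a+n,$$
with the parity of $a$ chosen so that $\theta'$ increases. As $a\to\infty$, the interval $W'$ tends to $q_t$ but never contains it. Fix $a$ so large that $W'\subseteq\Int C_{q_s}$ and $W'$ misses the finite $G_t$-orbits of $0$ and of the points $\overline{\theta z}$.

The \emph{seeds} are the point $0$, with reach $I_0$ and label $\infty$, and the points $\theta'z$, with the labels and reaches that (T1) prescribes in $I_0$. Every arm at a seed is $t$-safe. For $0$ this says that $t$ is safe. An arm at $\theta'z$ lies in $\cO$ because $W'\subseteq\Int C_{q_s}$. For an arm $(z,y)$ of $\bB^*$ we have
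$$\Gamma_t(\theta'z,\theta'y)=\red{\theta z,\theta y},$$
which is safe by Claim \ref{safe}. A prolonged arm has the same image under $\Gamma_t$ as $(\theta'z,\theta'(4))$, because the junction $\tau^a(c)$ lies between $T_t\theta'z$ and $T_t\theta'(4)$.

Let the vertices of $\bA'$ be $c$ and the points on the $G_t$-orbits of the seeds. Give $0$, $c$ and $q_t$ reach $I_0$ and label $\infty$. The arms at any other vertex $x$ are the $\Gamma_t$-iterates of seed arms that have tip $x$. Its label is the largest label of a seed whose orbit contains $x$. Endpoints of reaches are vertices, because the second coordinate of $\Gamma_t(x,y)$ is $G_t(y)$, $0$ or $c$. Thus $(t,\bA')$ is a model, all its arms lie in $\cO$, and $\theta'$ satisfies (T1). Let $\bS'$ be the marked interval on $I$ that it defines.

\begin{claim}\label{kappa}
$\kappa:\bS'\to\bU$ is admissible.
\end{claim}

\begin{proof}
The map $\kappa$ is monotone and its flat values are vertices. Every vertex of $\bS'$ lies in a block. Nothing needs checking over a vertex of $\bU$ with reach $I$ and label $\infty$. So consider a vertex $\tau^ix$ of $\bS'$ with $i<N$ and $x\in C_w$, where $w\ne0,c,q_s$. Its image is $\tau^iw$. The reach of $x$ in $\bA'$ lies in $\tilde R(w)$, and it contains an endpoint of $I_0$ only if $R(w)$ does. This gives (A1).

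For (A2), suppose that $\lm(w)\ne\infty$ and that the reach of $x$ leaves $C_w$ on both sides. It suffices to show that
\begin{equation}\label{labels}
\lm(x)\le\lm(w),\quad\text{with equality only if $x$ is the continuation of $w$.}
\end{equation}
A dominant seed has the signature of a vertex of $\bA$. Every other seed, including $0$, has a signature shared by no other seed. The point $x$ is not on the orbit of $0$, since its reach would then lie on one side of it. So there are two cases.

Suppose first that $x$ is on the orbit of just one seed $\theta'z$, and $z$ is not dominant. Put $u=\gamma^*z$. Two arms $(z,y_-)$ and $(z,y_+)$ have iterates with tip $x$ that leave $C_w$ in opposite directions. By Claim \ref{safe}(2), these iterates come after the hidden part. By (a) and (M3), $\lm(u)\le\lm(w)$. By (b), the points $T_t^n\theta y_\pm^*$ are at distance at least $\eta$ from $u$. They lie on opposite sides of $T_t^n\theta z$, and hence of $u$. So by \eqref{close} the points $\gamma^*y_\pm^*$ lie strictly on opposite sides of $u$. Claim \ref{safe}(1) now shows that $z$ is exposed for $\gamma^*$. As $z$ is not dominant,
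$$\lm(x)=\lm(z)<\lm(u)\le\lm(w).$$

Suppose instead that only dominant seeds pass through $x$. At least one does so after its hidden part, since the reach of $x$ leaves $C_w$. Hence $x$ is the continuation of $w$, and its orbit enters $C_{q_s}$ only at $q_t$. On the other hand, by (H2) and \eqref{M}, the last tip of a hidden part lies in $C_{q_s}\setminus\{q_t\}$. So every seed $\theta'z$ that passes through $x$ does so after its hidden part. By (M3), $\lm(z)=\lm(\gamma^*z)\le\lm(w)$ for each of them. This proves \eqref{labels}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Parts (1) and (2) hold by construction. By Claims \ref{Tadm} and \ref{kappa} and Lemma \ref{compose}, the map $h=\kappa T_t^{n'}$ is admissible on $\bS'$, and so also on $\bU'$. Condition (T1) holds for $\theta'$ in $\bU'$.

For (T2), note that $h\theta'=\kappa T_t^n\theta$. By \eqref{close}, $h\theta'=\gamma^*$ wherever the value of $\gamma^*$ is a vertex. Where $\gamma^*$ moves monotonically from a vertex $u$ to an adjacent vertex $u'$, the path $h\theta'$ stays in $[u,u']$. It cannot return to $u$ after reaching $u'$, since the blocks are more than $2\eta$ apart. Its turning values are vertices, so it is monotone there. Hence the traces agree.
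\end{proof}

\begin{proof}[Proof of Theorem \ref{slopes}]
We may assume that $\Omega_0$ is compact. A \emph{task} is an index $i$ together with a finite description of a marked interval $\bB$, with labels in $\N\cup\{\infty\}$, and of a trace of a map $\bB\to\bU_i$. The vertices of $\bU_i$ are named by their positions. List the tasks, independently of $L$ and with repetitions allowed, so that the $k$th has $i\le k$ and labels in $\{0,\dots,k,\infty\}$.

Start with a model $(s_0,\bA_0)$ with all labels $\infty$ and $s_0$ interior to $\Omega_0$, using Lemma \ref{param}. At stage $k$ we have a model $(s_k,\bA_k)$, a closed interval $\Omega_k$ with $s_k$ in its interior, and maps $p_l=\kappa_lT_{s_{l+1}}^{n_l}$ for $l<k$. By equicontinuity there is $\eps_k>0$ such that every composition $h_i\cdots h_{k-1}$, with $i\le k$, $h_l\in\{p_l,T_t^{n_l}\}$ and $t\in\Omega_0$, takes $\eps_k$-close points to $2^{-k}$-close points.

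Choose a frame with $\|\kappa_k-\id\|<\eps_k/2$ whose cells, for $k\ge1$, lie in the cells of the preceding frame. This defines $\bU_k$. For $k\ge1$, the map $p_{k-1}:\bU_k\to\bU_{k-1}$ is a morphism by Proposition \ref{step} and Lemma \ref{surgery}.

If the $k$th task describes a morphism $g:\bB\to\bU_i$, amalgamate it with $p_{i,k}$ to get $g':\bD\to\bU_k$, as in Proposition \ref{generic}. Otherwise let $g'=\id$. Apply Proposition \ref{step} to $g'$ twice, with $\eps<2^{-k}$, to get two distinct slopes interior to $\Omega_k$. Let $\xi_k$ select one of the two outcomes. This gives $(s_{k+1},\bA_{k+1})$ and $n_k$.

Choose a closed interval $\Omega_{k+1}\subseteq\Omega_k$ about $s_{k+1}$, of length less than $2^{-k}$, with the intervals for the two outcomes disjoint. Take it so small that, for all $t\in\Omega_{k+1}$,
$$\|T_t^{n_k}-T_{s_{k+1}}^{n_k}\|<\eps_k/2,$$
the orbit of $c$ returns to within $2^{-k}$ of $c$, and $c$ is not periodic with period at most $k$.

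Let $s=s(L,\xi)$ be the point of $\bigcap_k\Omega_k$. By Lemma \ref{surgery}, $p_k\sim g'f$ for some morphism $f$, so $(p_k)$ is $L$-generic. Since $\|p_k-T_s^{n_k}\|<\eps_k$, Lemma \ref{brown} gives
$$\varprojlim p_k\cong\varprojlim T_s^{n_k}\cong X_s.$$

For $T_s$, the point $c$ is recurrent and not periodic, so $\w(c)$ is perfect. For every $k$, the critical orbit of $T_{s_k}$ misses the open set $I_0\setminus\bigcup_vC_v$ given by the first frame. Hence so does the critical orbit of $T_s$. Since $T_s$ is locally eventually onto, $\w(c)$ contains no interval. It is therefore a Cantor set.

Stages $0,\dots,k$ use only $\xi_0,\dots,\xi_k$ and the restriction of $L$ to $\{0,\dots,k\}$. We make all choices once for each value of these finite data. Then $s$ is continuous, and it is one-to-one in $\xi$ by the disjointness above.
\end{proof}

\section{Restrictions on the Limit Complexity of Double Folds}\label{restrictions}

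Let $(Y,d)$ be a continuum. A continuous injection $\beta:[-1,1]\to Y$ is a \emph{double fold}, with \emph{center} $\beta(0)$, if both $x\mapsto\beta(|x|)$ and $x\mapsto\beta(-|x|)$ are uniform limits of continuous injections $[-1,1]\to Y$. This depends only on the arc and the center. It passes to subarcs having the center in their interior.

A \emph{window} is an open set $\cW\subseteq C([-1,1],Y)$ on which $d(\beta(0),\beta(-1))$ and $d(\beta(0),\beta(1))$ are bounded away from zero. Let $Z(\cW)$ be the set of centers of the double folds in $\cW$. The \emph{height} of $\cW$ is the supremum of the heights of the sets $Z(\cW)\cap A^\circ$, where $A^\circ$ ranges over the arcs of $Y$ with their endpoints removed. Let $\chi(Y)$ be the supremum of those heights of windows that are different from $\infty$. By compactness the notion of a window does not depend on the metric, so $\chi$ is a topological invariant.

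\begin{theorem}\label{rank}
$\chi(Y_\alpha)=\alpha$ for every countable ordinal $\alpha$.
\end{theorem}

Fix an $\alpha$-generic sequence $(p_k)$ with inverse limit $Y$. Let $\cP_k$ be the uniform closure of the set of maps $p_{k,l}\mu$, where $l\ge k$ and $\mu:[-1,1]\to I$ is continuous and monotone.

\begin{lemma}\label{arcs}
If $A$ is an arc in $Y$ and $A'\subseteq A^\circ$ is a subarc, then $\pi_k$ is monotone on $A'$ for all large $k$. If $\beta:[-1,1]\to Y$ is a uniform limit of continuous injections, then $\pi_k\beta\in\cP_k$ for all $k$. Conversely, a continuous $\beta$ is such a limit if $\pi_k\beta\in\cP_k$ for infinitely many $k$.
\end{lemma}

\begin{proof}
Let $H$ be a subcontinuum with $K_k=\pi_kH$ nondegenerate. By Lemma \ref{fold}(1), for $l\ge k$ we can choose $K_{l+1}\subseteq\pi_{l+1}H$ that $p_l$ maps monotonically onto $K_l$. The inverse limit of these intervals is an arc in $H$ that $\pi_k$ maps monotonically onto $\pi_kH$. For $H=A$ and $k$ large, this arc comes close to both ends of $A$, and so contains $A'$.

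It follows that any injection can be trimmed slightly to a map $\beta'$ with $\pi_l\beta'$ monotone for large $l$. Then $\pi_k\beta'=p_{k,l}\pi_l\beta'\in\cP_k$, which gives the second assertion.

For the third, the case $H=Y$ gives an arc that $\pi_l$ maps monotonically onto $I$. So every monotone $\mu$ is a limit of maps $\pi_l\beta'$ with $\beta'$ injective. Hence every element of $\cP_k$ is a limit of maps $\pi_k\beta'$ with $\beta'$ injective. Now use the fact that the fibers of $\pi_k$ shrink.
\end{proof}

For $x\ne u$, say that $(u,x)$ is \emph{realized at level $k$} if $\cP_k$ contains a map that goes monotonically from $x$ to $u$ and monotonically back. Then $\cP_k$ contains all such maps.

\begin{lemma}\label{real}
\begin{enumerate}
\item A pair realized at level $k$ is an arm of $\bU_k$.
\item Let $h:\bI\to\bU_k$ be admissible, and suppose that it maps its first lap onto $I$ by an increasing homeomorphism. Then $h\mu\in\cP_k$ for every continuous monotone $\mu$.
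\item Let $e:\bU_k\to\bU_{k'}$ be an embedding when labels are ignored. If $(u,x)$ is realized at level $k$, then $(eu,ex)$ is realized at level $k'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Say $u<x$. Let $p_{k,l}\mu$ approximate the path $x\to u\to x$, and let $K$ be the image of $\mu$. By Lemma \ref{fold}(1), $K$ contains a monotone passage between the minimum and the maximum of $p_{k,l}|_K$. The values at both ends of $K$ exceed the minimum, so the minimum is taken only at turning points. By (A1), the minimum and the maximum form an arm. The set of arms is closed, so $(u,x)$ is an arm.

(2) Copy the marking of $\bU_k$ onto the first lap, prolonging reaches as the definition of an embedding requires. This makes $h$ a morphism, so $hf\sim p_{k,l}$ for some $l$ and some morphism $f$. As $f$ maps an interval monotonically onto $I$, the assertion follows from \eqref{repar}.

(3) Let $\zeta$ be the tour of $p_{k,l}$. Let $h$ run injectively from $0$ to $1$, then injectively to $e(0)$, and then follow $ep_{k,l}\zeta$. The last part begins with a monotone passage from $e(0)$ to $e(1)$, which covers its image. So $h$ is foldable by Lemma \ref{fold}(3). Since $R(e(0))\supseteq[e(0),1]$, the map $h:\bI\to\bU_{k'}$ is admissible; labels play no role because $\bI$ has no exposed vertices. By (2), $ep_{k,l}\mu\in\cP_{k'}$ for all $l$ and $\mu$. Hence $e\cP_k\subseteq\cP_{k'}$.
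\end{proof}

Let $y$ be the center of a double fold. Trim the double fold slightly to an arc $A'$, and put $K_k=\pi_kA'$. For large $k$, the map $\pi_k$ is monotone on $A'$ and $y_k$ is not an endpoint of $K_k$. By Lemmas \ref{arcs} and \ref{real}(1), $y_k$ is then a vertex with $K_k\subseteq R(y_k)$. Also $p_k$ is monotone on $K_{k+1}$, so $y_{k+1}$ is exposed on $K_{k+1}$. By (A2) the labels $\lm(y_k)$ are eventually nonincreasing, and hence eventually constant. Call their final value $\lm(y)$.

\begin{lemma}\label{upper}
Let $\cW$ be a window and $A$ an arc. If $y\in Z(\cW)\cap A^\circ$ and $\lm(y)\ne\infty$, then $y$ has limit type at most $\lm(y)$ in $Z(\cW)\cap A^\circ$.
\end{lemma}

\begin{proof}
Take a subarc $A'\subseteq A^\circ$ about $y$, with diameter less than the lower bound in the definition of the window. Let $y'\in Z(\cW)$ be interior to $A'$. The union of $A'$ with a double fold in $\cW$ centered at $y'$ is an arc, and the ends of the double fold lie outside $A'$. So the double fold contains $A'$, and $A'$ is itself a double fold with center $y'$.

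Choose $k$ so that the remarks above hold for $y$ and $A'$ from level $k$ on, with $\lm(y_k)=\lm(y)$. If $y'\ne y$ is near $y$, then $y'_k$ is not an endpoint of $K_k$. By monotonicity, $y'_l$ is not an endpoint of $K_l$ for any $l\ge k$. Thus each such $y'_l$ is a vertex with $K_l\subseteq R(y'_l)$. There are finitely many vertices at level $k$, so $y_k'=y_k$ if $y'$ is near enough.

At the first $l>k$ with $y'_l\ne y_l$, condition (A2) gives $\lm(y_l')<\lm(y)$. Hence $\lm(y')<\lm(y)$. The lemma follows by induction on $\lm(y)$.
\end{proof}

\begin{lemma}\label{lower}
Let $x^-<u<x^+$, where $x^\pm$ are not vertices of $\bU_k$, and suppose that both pairs $(u,x^\pm)$ are realized at level $k$. Then there are an arc $A$, which $\pi_k$ maps monotonically onto $[x^-,x^+]$, and a set $Z\subseteq A\cap\pi_k^{-1}(u)$ such that $A$ is a double fold about every point of $Z$. The height of $Z$ is $\infty$ if $\lm(u)=\infty$, and exceeds $\lm(u)$ otherwise.
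\end{lemma}

\begin{proof}
We construct levels $k=k_0<k_1<\cdots$ and finite sets $Z_m$ of vertices of $\bU_{k_m}$. Each $z\in Z_m$ has a \emph{weight}, at most $\lm(z)$, and a map $e_z:\bU_k\to\bU_{k_m}$ with $e_z(u)=z$, which is an embedding when labels are ignored. The maps $e_z$ agree at all vertices other than $u$, so they have a common image $K_m$. Start with $Z_0=\{u\}$, weight $\lm(u)$ and $e_u=\id$.

At step $m$ select $z\in Z_m$ and a label $\ell$. If the weight of $z$ is $\infty$, then $\ell=\infty$; otherwise $\ell$ is less than that weight. Form $\bB$ from $\bU_{k_m}$ by blowing $z$ up to an interval whose endpoints $z'$ and $z''$ are vertices with labels $\lm(z)$ and $\ell$. Let $g:\bB\to\bU_{k_m}$ collapse this interval, and let the reaches in $\bB$ be the $g$-preimages of the old reaches. Then $g$ is a morphism with a section $j$ taking $z$ to $z'$. Sending $z$ to $z''$ instead gives a map $j'$ that is an embedding when labels are ignored.

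By genericity, $gf\sim p_{k_m,k_{m+1}}$ for some $k_{m+1}>k_m$ and some morphism $f$, with section $i$ say. Each $v\in Z_m$ gets a \emph{successor} $ijv$, with the same weight and the map $ije_v$. We also add the new point $iz''$, with weight $\ell$ and the map $ij'e_z$. These points form $Z_{m+1}$. They are interior to their reaches, and embeddings do not lower the labels of such vertices, so weights remain bounded by labels. If no choice of $\ell$ is possible, which happens only when $\lm(u)=0$, take $g=j=\id$ and add no new point.

The map $p_{k_m,k_{m+1}}i$ is monotone and agrees with $g$ at vertices. So $K_{m+1}$ maps monotonically onto $K_m$, successors map to their predecessors, and the new point maps to $z$. Also $p_{k,k_m}e_v$ fixes every vertex, for each $v\in Z_m$. Since $x^\pm$ are not flat values, they have unique preimages $x_m^\pm$ in $K_m$. After changing $e_v$ between vertices, we may suppose that $e_v(x^\pm)=x_m^\pm$. By Lemma \ref{real}(3), both pairs $(v,x_m^\pm)$ are realized at level $k_m$.

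Let $A$ be the inverse limit of the intervals $[x_m^-,x_m^+]$, and let $Z$ be the set of points of $A$ determined by chains of successors. By Lemma \ref{arcs}, $A$ is a double fold about each point of $Z$. Arrange the selections so that each chain is selected infinitely often with each permitted $\ell$. Then each point of $Z$ is a limit of other points of each permitted weight. So $Z$ has no isolated points if $\lm(u)=\infty$. Otherwise, by induction, every point of weight $\ell$ belongs to $Z^{(\ell)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rank}]
Suppose that a window $\cW$ contains a double fold $\beta$ whose center $y$ has $\lm(y)=\infty$. Trim $\beta$ slightly, staying in $\cW$. For large $k$, the map $\pi_k\beta$ is monotone, $y_k$ is not an endpoint of its image, and $\lm(y_k)=\infty$. For large $k$ it is also true that $\cW$ contains every $\beta'$ with $\pi_k\beta'$ sufficiently close to $\pi_k\beta$. Apply Lemma \ref{lower} with $u=y_k$ and with $x^\pm$ just inside the ends of the image of $\pi_k\beta$. For each point of $Z$, a suitable parametrization of $A$ with that center lies in $\cW$. So $\cW$ has height $\infty$.

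In every other window all centers have labels less than $\alpha$, so its height is at most $\alpha$ by Lemma \ref{upper}. Hence $\chi(Y_\alpha)\le\alpha$.

Now let $\ell<\alpha$. By Proposition \ref{generic} we may assume that $\bU_0$ has vertices $0,\frac12,1$, all with reach $I$, and that $\lm(\frac12)=\ell$. The light path with successive values $0,1,\frac12,1,0,\frac12,0$ is foldable and satisfies the hypotheses of Lemma \ref{real}(2). So $(\frac12,\frac14)$ and $(\frac12,\frac34)$ are realized at level $0$. By Lemma \ref{lower}, the window
$$\cW=\Big\{\beta:\ \big|\pi_0\beta(x)-\tfrac12-\tfrac x4\big|<\tfrac1{16}\text{ for all }x\in[-1,1]\Big\}$$
has height at least $\ell+1$.

Let $\beta\in\cW$ be a slightly trimmed double fold with center $y$, and let $K$ be the image of $\pi_l\beta$ for a large $l$. On $K$, the map $p_{0,l}$ takes values in $(0,1)$, and its end values lie on opposite sides of $\frac12$. Its only possible turning value there is $\frac12$, so it is monotone on $K$. The vertex $y_l$ is therefore exposed on $K$ and maps to $\frac12$. Thus $\lm(y)\le\ell$, and by Lemma \ref{upper} the height of $\cW$ is exactly $\ell+1$. Hence $\chi(Y_\alpha)\ge\alpha$.
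\end{proof}

The proof of Theorem \ref{mainthm} is now complete.

\section{The Homeomorphism Relation is Complete Analytic}\label{final}

An analytic subset of a Polish space is \emph{complete analytic} if every analytic set is its preimage under some Borel map. Such a set is not Borel. By a theorem of Lusin and Sierpi\'nski, \cite[Theorem 27.12]{Kec}, the set of $L\in\LO$ that are not well-orders is complete analytic.

\begin{theorem}\label{analytic}
For every nondegenerate interval $\Omega_0\subseteq(\sqrt2,2)$, the set
$$E=\{(s,t)\in\Omega_0\times\Omega_0:X_s\text{ is homeomorphic to }X_t\}$$
is complete analytic. It remains so when both slopes are required to have a Cantor set as postcritical $\w$-limit set.
\end{theorem}

\begin{proof}
The compact sets $X_s\subseteq I^\N$ and $\w(c)\subseteq I$ are Borel functions of $s$. Homeomorphism of compacta is an analytic relation, since a homeomorphism is coded by its compact graph. So both sets are analytic.

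For $L\in\LO$, let $L+1\in\LO$ be obtained by transporting $L$ to the positive integers and placing $0$ on top. If $L$ is a well-order, then $\wf(L+1)=\wf(L)+1$. Otherwise $\wf(L+1)=\wf(L)$. Fix $\xi$. By Theorem \ref{mainthm}, the continuous map
$$L\mapsto\big(s(L,\xi),\,s(L+1,\xi)\big)$$
takes $L$ into $E$ exactly when $L$ is not a well-order. Both of its coordinates are slopes for which $\w(c)$ is a Cantor set.
\end{proof}

Theorem \ref{mainthm} also shows how little of the dynamics a core can remember. The shift on $X_s$ is mixing and has entropy $\log s$. So each single continuum $Y_\alpha$ carries mixing homeomorphisms, all of them natural extensions of tent maps, whose entropies take continuum many values in every subinterval of $(\frac12\log2,\log2)$. Theorem \ref{analytic} concerns $E$ as a set of pairs; we have not determined its exact position among equivalence relations under Borel reducibility.

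\end{document}
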